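\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\K}{\mathbf K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}

\begin{document}

\title[Hilbert's fourth problem on closed manifolds]{Hilbert's fourth problem on closed manifolds:\\ curvature forces projective flatness}
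\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The constant curvature solutions of Hilbert's fourth problem are classified by assuming that geodesics are straight lines. We show that on closed manifolds of flag curvature $-1$ this assumption is a consequence of the curvature condition, at the regularity that Hilbert metrics actually have. A closed $C^1$ Finsler manifold with a smooth family of geodesics has flag curvature $-1$ if and only if it is a strictly convex real projective manifold with its Hilbert metric. This holds in every dimension, without reversibility. We also prove a Beltrami theorem that involves no metric. In dimension at least three, a topologically transitive spray of scalar curvature without conjugate points on a closed manifold is locally projectively flat, with exactly one family of exceptions: the horocycles in the complex geodesics of complex hyperbolic manifolds.
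\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}
Hilbert's fourth problem asks for the geometries whose shortest paths are straight lines. Its basic example lives on a bounded convex domain $\Omega\subset\R^n$. If $\Phi(x,\cdot)$ is the Minkowski functional of $\Omega-x$, the {\it Hilbert metric} is
\begin{equation}\label{hilbert}
\mathsf H(x,y)=\tfrac12\{\Phi(x,y)+\Phi(x,-y)\}.
\end{equation}
When $\partial\Omega$ is smooth and strongly convex, $\mathsf H$ has flag curvature $\K=-1$. Funk \cite{Fu} and Berwald \cite{Ber} characterized it by this property among complete reversible projectively flat metrics. Shen \cite{Sh2} and Li \cite{Li} obtained the local classification of projectively flat metrics of constant flag curvature. Li and Zhao \cite{LZ} asked how this local structure governs global topology, and classified the forward complete metrics with $\K\le0$ on convex domains. Uniqueness and maximal domains were then treated by Li, Liu and Zhang \cite{LLZ}. All these works assume projective flatness. Unlike in Beltrami's theorem, it does not follow locally from constancy of the flag curvature; see Bao--Robles--Shen \cite{BRS}.

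For closed manifolds the classical result is due to Akbar-Zadeh \cite{AZ}: a smooth Finsler metric with $\K=-1$ is Riemannian. Mo and Shen \cite{MS} showed that smooth metrics of negative scalar flag curvature are of Randers type when $n\ge3$. Both proofs rest on a bound for the Cartan tensor, which involves three derivatives of the metric.

These theorems do not see the main closed examples. Let $\Omega$ be strictly convex, and let $\Gamma$ be a discrete group of projective transformations acting freely and cocompactly on it. Then $\mathsf H$ descends to $\Omega/\Gamma$, which is called a {\it strictly convex projective manifold}. Such structures form large families on surfaces (Goldman \cite{Go}), and for $n\geq4$ they exist on manifolds with no hyperbolic metric (Kapovich \cite{Ka}). The boundary $\partial\Omega$ is $C^1$, but it is $C^2$ only for an ellipsoid (see Benoist \cite{Ben}). Nevertheless the geodesics form a smooth family, and the curvature is defined and equals $-1$ in the formalism of Foulon \cite{Fo}; see also Crampon \cite{Cr}. This leads to the following question.

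\medskip
{\it Is every closed manifold of flag curvature $-1$ a solution of Hilbert's fourth problem?}
\medskip

\noindent We answer it affirmatively for strictly convex metrics of class $C^1$.

\subsection{Main results}
The paper contains three results.
\begin{enumerate}[{\rm (I)}]
\item \textbf{Classification for $\K=-1$.} The closed $C^1$ Finsler manifolds with $\K=-1$ are exactly the strictly convex projective manifolds (Theorem \ref{main}).
\item \textbf{A Beltrami theorem for sprays.} Transitive sprays of scalar curvature without conjugate points are projectively flat, apart from one explicit family (Theorem \ref{dichotomy}).
\item \textbf{Convexity.} In negative curvature they come from properly convex domains (Theorem \ref{negative}).
\end{enumerate}

Throughout, $M$ is a connected manifold of dimension $n\ge2$, and sprays are $C^\infty$ on $TM\backslash\{0\}$. A spray has {\it scalar curvature} $R=R(x,y)$ if its Riemann curvature has the form $R^i_{\ k}=R\,\delta^i_k-\tau_ky^i$. This is automatic for $n=2$. A {\it projective parameter} on a geodesic is then a quotient of two independent solutions of $h''+Rh=0$. Both notions depend only on the oriented, unparametrized geodesics.

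\begin{definition}\label{def}
A {\it $C^1$ Finsler manifold with $\K=-1$} is a pair $(M,F)$ with the following properties.
\begin{enumerate}[{\rm (F1)}]
\item $F$ is $C^1$ on $TM\backslash\{0\}$, and each $F(x,\cdot)$ is a possibly asymmetric norm with strictly convex unit ball.
\item There is a spray whose geodesics satisfy the Euler--Lagrange equation $\frac{d}{dt}F_{y^i}=F_{x^i}$.
\item This spray has scalar curvature, and $e^{2s}$ is a projective parameter on every geodesic, where $s$ is the $F$-arclength.
\end{enumerate}
\end{definition}

For a smooth Finsler metric, (F3) is equivalent to $\K=-1$ in the usual sense, since $e^{\pm s}$ solve $h''-h=0$. Condition (F2) is what gives a meaning to Jacobi fields, and hence to curvature, when $F$ is only $C^1$.

\begin{theorem}\label{main}
Let $M$ be closed, of dimension $n\ge2$. Then $(M,F)$ is a $C^1$ Finsler manifold with $\K=-1$ if and only if $M$ is a strictly convex projective manifold $\Omega/\Gamma$ and $F$ is its Hilbert metric.
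\end{theorem}

Thus Akbar-Zadeh's theorem describes the smooth members of a much larger class, and this class is exactly the one found by Hilbert. Combining Theorem \ref{main} with \cite{Ben,Go} gives the following.

\begin{corollary}
A closed $C^1$ Finsler manifold with $\K=-1$ is reversible and locally projectively flat. Its fundamental group is word hyperbolic and its geodesic flow is Anosov. On a closed orientable surface of genus $g\ge2$, these metrics form, up to isotopy, a cell of dimension $16g-16$.
\end{corollary}

Our second theorem needs no metric. A spray is {\it transitive} if its flow on the bundle of tangent rays has a dense forward orbit. Let $(M,h,J)$ be a complex hyperbolic manifold of holomorphic sectional curvature $-4$. Its {\it horocycle spray} is given by
\[
\nabla_{\dot\gamma}\dot\gamma=2|\dot\gamma|\,J\dot\gamma .
\]
The geodesics of this spray are the horocycles of the complex geodesics.

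\begin{theorem}\label{dichotomy}
Let $M$ be closed, of dimension $n\ge3$. For a transitive spray of scalar curvature without conjugate points on $M$, exactly one of the following holds:
\begin{enumerate}[\rm (i)]
\item the spray is locally projectively flat;
\item $M$ is a complex hyperbolic manifold, and the spray has the same oriented geodesics as its horocycle spray.
\end{enumerate}
Conversely, the horocycle spray of every closed complex hyperbolic manifold is transitive, has scalar curvature, and has no conjugate points.
\end{theorem}

\begin{theorem}\label{negative}
Let $M$ be closed, of dimension $n\ge3$, with a transitive spray of scalar curvature $R$. Assume one of the following:
\begin{enumerate}[\rm (a)]
\item $R<0$;
\item {\rm (F3)} holds for some continuous, positive, positively $1$-homogeneous function $F$ on $TM\backslash\{0\}$.
\end{enumerate}
Then $M=\Omega/\Gamma$ for a properly convex domain $\Omega$, and the geodesics are the projective lines. In case {\rm (b)}, $F$ is the Hilbert metric.
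\end{theorem}

Theorem \ref{negative} assumes neither differentiability nor convexity of $F$. We do not know whether transitivity can be removed from it. Theorem \ref{main} has no dynamical hypothesis.

The proofs use a geometric structure on the space of geodesics, found by Cartan \cite{Ca} for $n=2$ and studied by Grossman \cite{Gs} for $n\ge3$. Recurrence forces this structure to have local symmetries. That principle is due to Gromov \cite{Gr}, and was applied to Anosov flows by Benoist, Foulon and Labourie \cite{BFL}. The new ingredient is Lemma \ref{compact}. Because a spray is defined on a whole sphere of directions, a symmetry fixing a point must act there by rotations, unless the Douglas tensor vanishes. In Theorem \ref{main} this makes $F$ smooth on an open subset of the region where flatness fails, and Akbar-Zadeh's argument can be applied on that subset.

\medskip\noindent\textbf{Organization.}
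Section \ref{prelim} describes the space of geodesics and the flat case. Section \ref{symm} studies local symmetries. Section \ref{secmain} proves Theorem \ref{main}, and Section \ref{sectrans} proves Theorems \ref{dichotomy} and \ref{negative}. Two complementary lemmas on $C^1$ metrics are proved in the Appendix.

\section{Preliminaries}\label{prelim}

In the rest of the paper $M$ is closed, and $|\cdot|$ is an auxiliary Riemannian norm.

\subsection{Elements from spray geometry}
We follow Shen \cite{Sh1}. Let $\pi:\Sigma=(TM\backslash\{0\})/\R_+\to M$ be the bundle of tangent rays, with vertical distribution $\cV$. A spray $S=y^i\partial_{x^i}-2G^i\partial_{y^i}$ defines an oriented line field $\cX$ on $\Sigma$. Let $X$ be its generator of unit speed for $|\cdot|$, with flow $\varphi_t$. The {\it Douglas tensor}
\[
D^i_{jkl}(x,y)=\Big[G^i-\tfrac1{n+1}G^m_{y^m}\,y^i\Big]_{y^jy^ky^l}
\]
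depends only on $\cX$, and is positively homogeneous of degree $-1$ in $y$.

Suppose that $S$ has scalar curvature, and fix a geodesic. Modulo the velocity, Jacobi fields satisfy $Y''+RY=0$ in a parallel frame. Let $E$ be the space of parallel sections of the normal bundle, and $H$ the plane of solutions of $h''+Rh=0$. At each point $v$ of the corresponding orbit in $\Sigma$ we obtain identifications
\begin{equation}\label{segre}
T_v\Sigma/\cX_v\cong H\otimes E,\qquad \cV_v\cong H_v\otimes E,
\end{equation}
where $H_v\subset H$ is the line of solutions vanishing at $v$. The first identification is compatible with $d\varphi_t$. The subspaces $h\otimes E$, $h\ne0$, are called {\it $\alpha$-planes}. Their family is determined by the images of $\cV$ under the flow. Hence it is flow-invariant and depends only on $\cX$.

The map $v\mapsto H_v$ is an immersion of the orbit into $\mathbb P(H)\cong\RP^1$, called the {\it development}. Projective parameters are the projective coordinates of $H_v$. There are no conjugate points exactly when every development is injective.

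When $n=2$, write the geodesics locally as $u''=f(x,u,p)$ with $p=u'$, and put
\begin{equation}\label{cartaninv}
\cT=\partial_x+p\,\partial_u+f\partial_p,\qquad
R=-f_u+\tfrac12\cT f_p-\tfrac14f_p^2,\qquad
I=\cT R_p-f_pR_p-3R_u .
\end{equation}
Here $R$ is the curvature for the parameter $x$. Expanding gives
\[
2I=\cT^2f_{pp}-4\cT f_{pu}-f_p\cT f_{pp}+4f_pf_{pu}-3f_uf_{pp}+6f_{uu},
\]
which is the classical invariant of Tresse and Cartan \cite{Ca}.

We call $S$ {\it torsion-free} if either $n\ge3$ and $S$ has scalar curvature, or $n=2$ and $I\equiv0$. The following criterion is classical; see \cite{Do,Sh1} for $n\ge3$ and \cite{Ca,Br} for $n=2$.

\begin{theorem}\label{douglas}
A torsion-free spray with $D\equiv0$ is locally projectively flat.
\end{theorem}

\subsection{The space of geodesics}\label{cartan}
Let $S$ be torsion-free, and let $\cN$ be the space of orbits in a flow box of $\Sigma$. For $n\ge3$, the $\alpha$-planes define an almost Grassmannian structure of type $(2,n-1)$ on $\cN$. For $n=2$, the condition $I=0$ means that the fibres of $\pi$ project to the geodesics of a projective structure on $\cN$; see \cite{Ca,Br}.

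In both cases the structure determines a principal $P$-bundle $\cG\to\cN$ with a Cartan connection $\omega$. Here $P\subset\mathrm{PGL}(n+1,\R)$ is the stabilizer of a $2$-plane; see \cite[\S4.1]{CS}. The construction is natural and of finite order. Infinitesimal automorphisms of $\cN$ correspond to vector fields preserving $\omega$.

Let $\cK_r:\cG\to W_r$ collect the curvature function of $\omega$ and its derivatives up to order $r$. It is equivariant for an algebraic representation $W_r$ of $P$. We use two standard facts.
\begin{enumerate}[{\rm (C1)}]
\item (Cartan's theorem on coframes; see \cite[Chapter 14]{Ol} and \cite{Pe}.) Suppose that $d\cK_r$ and $d\cK_{r+1}$ have the same constant rank on an open set. Then the germs of vector fields preserving $\omega$ form a locally constant sheaf there. Evaluation at $b$ maps its stalk isomorphically onto $\ker d\cK_{r+1}(b)$.
\item The orbits of $P$ in $W_r$ are locally closed. Each stabilizer $L$ has finitely many components, and $P/L$ is homeomorphic to the orbit.
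\end{enumerate}

By naturality, the bundles $\cG$ pull back to a single $P$-bundle $\widehat\cG\to\Sigma$. The flow lifts to it, and the lifted flow preserves every $\cK_r$. A frame $b$ over $v$ identifies $\mathbb P(H)$ with $\RP^1$. Let $\theta(b)\in\RP^1$ be the image of $H_v$. Then $\theta(bp)=p^{-1}\theta(b)$ for $p\in P$, and along a lifted orbit $\theta$ is the development.

Let $\fs_v$ be the Lie algebra of germs at $v$ of vector fields on $\Sigma$ that preserve both $\cX$ and $\cV$.

\begin{lemma}\label{lift}
Each element of $\fs_v$ is the prolongation of a unique germ of vector field on $M$ at $\pi(v)$. Projection identifies $\fs_v$ with the germs of infinitesimal automorphisms of $\cN$ at the orbit of $v$.
\end{lemma}
\begin{proof}
A field preserving $\cV$ projects to $M$. Since $d\pi(\cX_v)$ is spanned by $v$, a field that also preserves $\cX$ is the prolongation of its projection. Such a field clearly induces an infinitesimal automorphism of $\cN$.

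Conversely, $v\mapsto H_v\otimes E$ identifies $\Sigma$ locally with the bundle of $\alpha$-planes over $\cN$. Under this identification $\cX$ is vertical and $\cX\oplus\cV$ is the tautological distribution. So an infinitesimal automorphism lifts uniquely to a field preserving these two distributions. For $n=2$ the lift preserves $\cV$ by the definition of the projective structure.

For $n\ge3$ it suffices to note that $\cV$ is the only integrable complement of $\cX$ in $\cX\oplus\cV$. Indeed, a complement has the form $\{Y+\lambda(Y)X:Y\in\cV\}$. Its integrability gives
\[
\lambda(Y)[X,Y']-\lambda(Y')[X,Y]\equiv0\pmod{\cX\oplus\cV}.
\]
The map $Y\mapsto[X,Y]$ is injective modulo $\cX\oplus\cV$, and $\cV$ has rank at least two. Hence $\lambda=0$.
\end{proof}

\subsection{Convexity in the flat case}
Suppose that the development of the geodesic through $y\in TM\backslash\{0\}$ is injective, with two distinct endpoints. Choose a projective parameter $z$ that maps it increasingly onto $(0,\infty)$, and put $k(y)=\frac12\,d(\ln z)(y)$. For all other geodesics put $k=0$. Condition (F3) says precisely that $k=F$.

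The next lemma is a form of a theorem of Kobayashi \cite{Ko}.

\begin{lemma}\label{convex}
Suppose that $S$ is locally projectively flat and that $k(y)\ge c|y|$ for some $c>0$. Then $M=\Omega/\Gamma$ with $\Omega$ properly convex, the geodesics are the projective lines, and $k$ is the Hilbert metric.
\end{lemma}
\begin{proof}
The flat charts form a projective atlas, with a developing map $\widetilde M\to\mathbb S^n$. It sends each geodesic injectively onto an arc of a great circle of length less than $\pi$. Hence the set of points reached by geodesics from a given $x\in\widetilde M$ is open.

This set is also closed. Let $\sigma_j$ be segments from $x$ to points $x_j\to x'$. Each $\sigma_j$ extends beyond both of its ends by a spherical length $\delta>0$ that does not depend on $j$. The cross-ratio then bounds its $k$-length by $\ln(1/\sin\delta)$. So the lengths of the $\sigma_j$ for $|\cdot|$ are bounded, and a subsequence converges to a segment from $x$ to $x'$.

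Thus any two points of $\widetilde M$ are joined by a geodesic. The developing map is therefore injective, and its image $\Omega$ is convex. Since $\Omega$ contains no open half great circle, it is properly convex. By its definition, $k$ is the Hilbert metric of $\Omega$.
\end{proof}

\section{Local symmetries of torsion-free sprays}\label{symm}

In this section $S$ is torsion-free and $D\not\equiv0$. Let $\rho_r(v)$ be the rank of $d\cK_r$ at a frame over $v$. It is bounded, lower semicontinuous in $v$, and nondecreasing in $r$. It depends naturally on a finite jet of $\cX$ at $v$.

Let $\rho_*$ be the maximum of $\rho_r(v)$ over all $r$ and all $v$ with $D(v)\neq0$. Fix an $r$ for which it is attained, and set
\[
\cW=\{v\in\Sigma: D(v)\ne0,\ \rho_r(v)=\rho_*\},\qquad \cK=\cK_{r+1}.
\]
The set $\cW$ is open and nonempty, and $\rho_r=\rho_{r+1}=\rho_*$ on it. By (C1) and Lemma \ref{lift}, $\fs$ is a locally constant sheaf on $\cW$.

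We regard $\fs_v$ as an algebra of germs on $M$. On a small box in $\cW$ with connected fibres, a section of $\fs$ is the prolongation of a single vector field. Consequently,
\begin{equation}\label{constant}
\text{$\fs_v$ is constant along every path in $\cW\cap\pi^{-1}(x)$.}
\end{equation}

\subsection{Compactness of the isotropy}

\begin{lemma}\label{compact}
Let $v\in\cW$ and $x=\pi(v)$. Let $\xi\in\fs_v$ vanish at $x$, and let $A\in\mathrm{End}(T_xM)$ be its linear part. Then the following hold:
\begin{enumerate}[\rm (i)]
\item for every $t\in\R$, the ray $v_t=e^{tA}v$ lies in $\cW$, and the time-$t$ map of $\xi$ carries the germ of $\cX$ at $v$ to its germ at $v_t$;
\item the group $\{e^{tA}:t\in\R\}$ is bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Since $\xi(x)=0$, the time-$t$ map $\Psi_t$ of $\xi$ is defined near $x$ for every $t$. It acts on all directions, and its differential at $x$ is $e^{tA}$.

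Let $\mathcal I$ be the component of $0$ in the open set $\{t:v_t\in\cW\}$. By \eqref{constant}, $\xi\in\fs_{v_t}$ for all $t\in\mathcal I$. Hence $\Psi_t^*\cX=\cX$ near $v$ for such $t$.

Suppose that $t_0$ is a finite endpoint of $\mathcal I$. By continuity in $t$, the line fields $\Psi_{t_0}^*\cX$ and $\cX$ have the same infinite jet at $v$. Therefore $D(v_{t_0})\ne0$ and $\rho_r(v_{t_0})=\rho_*$. Thus $v_{t_0}\in\cW$, a contradiction. So $\mathcal I=\R$.

(ii) Part (i) applies to $\xi$ at all rays over $x$ close to $v$. So for $y$ in an open cone of $T_xM$ we have $D(x,y)\neq0$ and
\[
D(x,e^{tA}y)=e^{tA}\cdot D(x,y),\qquad\forall t\in\R,
\]
where the dot denotes the action on tensors. Since $D(x,\cdot)$ is continuous on the whole sphere and homogeneous of degree $-1$, we get
\begin{equation}\label{product}
|e^{tA}y|\;\big|e^{tA}\cdot D(x,y)\big|\le C,\qquad\forall t\in\R .
\end{equation}

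Consider the complex span of the tensors $e^{tA}\cdot D(x,y)$, $t\in\R$. It carries a nonzero linear functional which is an eigenvector of the dual action. This functional cannot vanish on the generator $D(x,y)$. Hence
\[
|e^{tA}\cdot D(x,y)|\ge c\,e^{\mu t},\qquad\forall t\in\R,
\]
where $c>0$ depends on $y$, and $\mu$ belongs to a finite set determined by $A$. By \eqref{product}, the curve $e^{t(A+\mu)}y$ is bounded on $\R$.

For a fixed $\mu$, the vectors $y$ with this property form a linear subspace. Finitely many of these subspaces cover an open cone, so one of them is $T_xM$. For the corresponding $\mu$, the group $e^{t(A+\mu)}$ is bounded.

It follows that $|e^{tA}y|$ is comparable to $e^{-\mu t}$. As $D$ has one upper and three lower indices, $|e^{tA}\cdot D(x,y)|$ is comparable to $e^{2\mu t}$. Now \eqref{product} says that $e^{\mu t}$ is bounded on $\R$. Thus $\mu=0$.
\end{proof}

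\subsection{Symmetries produced by recurrence}
Let $v\in\cW$, let $b$ be a frame over $v$, and let $L\subset P$ be the stabilizer of $\cK(b)$. By (C1), the Lie algebra $\fl$ of $L$ is the subalgebra of $\fs_v$ that fixes the orbit of $v$, regarded as a point of $\cN$.

Let $\bar L$ and $\bar\fl$ be the images of $L$ and $\fl$ in $\mathrm{PGL}(2,\R)$ and $\mathfrak{sl}(2,\R)$. An element of $\fl$ is tangent to the geodesic. Through the development, it acts on the geodesic as its image in $\bar\fl$ acts on $\RP^1$.

We call $v$ {\it recurrent} if $\varphi_{t_j}v\to v$ for some $t_j\to+\infty$. Write $b(t)$ for the lifted orbit of $b$.

\begin{lemma}\label{recurrence}
At every $v\in\cW$ we have $\dim\bar\fl\le1$. If $v$ is recurrent and there are no conjugate points, then the following hold:
\begin{enumerate}[\rm (i)]
\item there are $t_j\to+\infty$ and $l_j\in L$ with $b(t_j)\,l_j\to b$;
\item $\dim\bar\fl=1$, and $\bar\fl$ is hyperbolic or parabolic.
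\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\dim\bar\fl\ge2$. Then $\bar\fl$ contains the stabilizer in $\mathfrak{sl}(2,\R)$ of some point of $\RP^1$. Take $v'\in\cW$ near $v$ on the same orbit, whose development is a different point. Some element of $\bar\fl$ has a simple zero there. The corresponding field on $M$ vanishes at $\pi(v')$, and its linear part has a nonzero real eigenvalue in the direction $v'$. This contradicts Lemma \ref{compact}(ii).

(i) Choose $p_j\in P$ with $b(t_j)p_j\to b$. Since $\cK(b(t_j))=\cK(b)$, we have $p_j^{-1}\cK(b)\to\cK(b)$. By (C2), we can write $p_j=l_jq_j$ with $l_j\in L$ and $q_j\to1$. Hence $b(t_j)l_j\to b$.

(ii) Suppose that $\bar L$ is relatively compact. Then it preserves a Riemannian metric on $\RP^1$. By (i), the lengths of the arcs $\theta(b([t_j,t_j+1]))$ converge to the length of $\theta(b([0,1]))$, which is positive. Infinitely many of these arcs are pairwise disjoint, because the development is injective. This is impossible on a circle.

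So $\bar L$ is not relatively compact. It has finitely many components, so $\bar\fl$ is neither zero nor elliptic.
\end{proof}

\section{Closed Finsler manifolds with $\K=-1$}\label{secmain}

\subsection{Two consequences of $C^1$ regularity}
The following lemmas are well known for smooth metrics. Their proofs in class $C^1$ are given in the Appendix.

\begin{lemma}\label{measure}
If {\rm (F1)} and {\rm (F2)} hold, then $\varphi_t$ preserves a finite measure of full support on $\Sigma$. In particular, recurrent points are dense.
\end{lemma}

\begin{lemma}\label{surface}
If $n=2$ and {\rm (F1)--(F3)} hold, then $I\equiv0$.
\end{lemma}

\subsection{Global characterization of manifolds}

\begin{proof}[Proof of Theorem \ref{main}]
We recall from \cite[Th\'eor\`eme 1.1]{Ben} that a properly convex domain with a compact quotient is strictly convex if and only if its boundary is $C^1$.

Let $\Omega/\Gamma$ be a strictly convex projective manifold. Then \eqref{hilbert} satisfies (F1). Projective lines minimize length, and they are the geodesics of any torsion-free connection in the projective class. This gives (F2). The cross-ratio formula for the Hilbert distance gives (F3).

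Conversely, assume (F1)--(F3). By Lemma \ref{surface}, the spray is torsion-free in every dimension. It has no conjugate points, by (F3). We claim that $D\equiv0$. Suppose not, and let $\cW$ be as in Section \ref{symm}.

\smallskip
{\bf Step 1.} We locate the endpoints of the development at recurrent points.

For $b\in\widehat\cG$, let $\theta_+(b)$ and $\theta_-(b)$ be the forward and backward endpoints of the development. By (F3), they are determined by the values of $\theta$ at the $F$-times $-1,0,1$. Hence the maps $\theta_\pm$ are continuous. They are also $P$-equivariant and constant along lifted orbits.

Let $v\in\cW$ be recurrent, and take $t_j,l_j$ from Lemma \ref{recurrence}. Writing $\bar l_j$ for the image of $l_j$ in $\bar L$, we have
\[
\bar l_j^{-1}\theta_\pm(b)\to\theta_\pm(b),\qquad \bar l_j^{-1}\theta(b(t_j))\to\theta(b).
\]
Let $a_j$ be the projective map that fixes $\theta_\pm(b)$ and sends $\theta(b)$ to $\theta(b(t_j))$. Its multiplier tends to infinity. The limits above, taken at three distinct points, show that $\bar l_j^{-1}a_j\to1$.

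So for large $j$ the element $\bar l_j$ is hyperbolic, and its fixed points tend to $\theta_\pm(b)$. A power of $\bar l_j$ lies in the one-parameter group generated by $\bar\fl$. Hence the fixed points of $\bar l_j$ are the zeros of $\bar\fl$. It follows that $\bar\fl$ is hyperbolic, with zeros $\theta_+(b)$ and $\theta_-(b)$.

\smallskip
{\bf Step 2.} We show that $F$ is smooth on a flow-invariant open set meeting $\cW$.

Choose a nonempty open subset of $\cW$ on which the evaluation map $\fs\to T\cN$ has constant rank. There its kernel $\fl$ varies smoothly. By Lemma \ref{measure}, this subset contains a recurrent point $v_0$.

At $v_0$ the algebra $\bar\fl$ is a hyperbolic line, and $\dim\bar\fl\le1$ throughout $\cW$. So on a neighbourhood $\cW_0\subset\cW$ of $v_0$, $\bar\fl$ is a smoothly varying hyperbolic line. Its two zeros vary smoothly as well. By Step 1 they equal $\theta_\pm$ at all recurrent points of $\cW_0$. By density and continuity, they equal $\theta_\pm$ everywhere on $\cW_0$.

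Thus $\theta_\pm$ are smooth over $\cW_0$, and hence over $\mathcal U=\bigcup_t\varphi_t(\cW_0)$. Since $F=k$ is computed from $\theta$ and $\theta_\pm$, the metric $F$ is $C^\infty$ on the cone over $\mathcal U$.

\smallskip
{\bf Step 3.} We obtain a contradiction.

By (F1), the map $y\mapsto F_y(x,y)$ is a homeomorphism from the sphere of rays onto the boundary of the dual unit ball. It sends open sets to sets of positive area. By Sard's theorem, the angular Hessian $F_{yy}$ is therefore positive definite on $T_xM/\R y$ at some point of $\cW_0$. It remains so on a nonempty open set $\cW_1\subset\cW_0$.

Differentiating the Euler--Lagrange equation in $y$ shows that $F_{yy}$ is parallel along geodesics. So $F$ is a smooth, strongly convex Finsler metric on the cone over $\bigcup_t\varphi_t(\cW_1)$. Its geodesics there are those of $S$, and its flag curvature is $-1$ by (F3).

We now follow Akbar-Zadeh \cite{AZ}; see also \cite[Chapter 12]{BCS}. Along a unit-speed geodesic, in a parallel orthonormal frame, the Cartan tensor satisfies the local identity $\ddot{\mathbf C}=\mathbf C$. Hence
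\[
\mathbf C(s)=e^s\mathbf C_++e^{-s}\mathbf C_- .
\]
At a recurrent point of $\cW_1$ we have $\|\mathbf C(s_j)\|\to\|\mathbf C(0)\|$ for some $s_j\to+\infty$. This forces first $\mathbf C_+=0$ and then $\mathbf C_-=0$.

By density, $\mathbf C=0$ on $\cW_1$. So $F^2$ is locally quadratic in $y$ there, and so are its geodesic coefficients. Thus $D=0$ on $\cW_1$, which contradicts $\cW_1\subset\cW$.

\smallskip
We have proved $D\equiv0$. By Theorem \ref{douglas} and Lemma \ref{convex}, $M=\Omega/\Gamma$ with $\Omega$ properly convex, and $F=k$ is the Hilbert metric. The two convex summands in \eqref{hilbert} have a differentiable sum, so each of them is differentiable. Hence $\partial\Omega$ is $C^1$, and $\Omega$ is strictly convex.
\end{proof}

\section{Transitive sprays of scalar curvature}\label{sectrans}

\subsection{Circles in complex space forms}
The following computation is classical in the theory of K\"ahler magnetic flows; cf.\ Adachi \cite{Ad}.

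\begin{lemma}\label{magnetic}
Let $(h,J)$ be a K\"ahler structure of constant holomorphic sectional curvature $c$, in real dimension $n\ge4$, and let $\beta>0$. The spray $\nabla_{\dot\gamma}\dot\gamma=\beta|\dot\gamma|J\dot\gamma$ has scalar curvature if and only if $c+\beta^2=0$. In that case it has no conjugate points and $k\equiv0$.
\end{lemma}
\begin{proof}
Let $v=\dot\gamma$ be a unit vector. A variation through unit-speed solutions satisfies
\[
Y''+R^h(Y,v)v=\beta JY',\qquad h(Y',v)=0.
\]
Write $Y=f_1v+f_2Jv+e^{\beta tJ/2}Z$, where $Z$ is orthogonal to $v$ and $Jv$. The constraint reads $f_1'=\beta f_2$. The remaining equations become
\[
f_2''+(c+\beta^2)f_2=0,\qquad Z''+\tfrac14(c+\beta^2)Z=0 .
\]
So the Jacobi endomorphism on the normal bundle has eigenvalues $c+\beta^2$ and $\frac14(c+\beta^2)$. It is scalar exactly when $c+\beta^2=0$. Then $t\in\R$ is a projective parameter, which gives the last assertion.
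\end{proof}

\subsection{Global characterization of sprays}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
We first consider the horocycle spray of a closed complex hyperbolic manifold of real dimension $2m\geq4$. By Lemma \ref{magnetic}, it has scalar curvature and no conjugate points. Its flow on
\[
\Sigma=\Gamma\backslash\mathrm{PU}(m,1)/\mathrm U(m-1)
\]
is induced by a unipotent one-parameter subgroup. It is ergodic by Moore's theorem \cite{Mo}, and hence transitive. Its geodesics are not reversible, so it is not projectively flat. This proves the converse statement, and shows that (i) and (ii) exclude each other.

Now let $S$ satisfy the hypotheses, and suppose that (i) fails. By Theorem \ref{douglas}, $D\not\equiv0$. Take $\cW$ and $\cK$ as in Section \ref{symm}. Fix $v_*\in\cW$ with a dense forward orbit.

\smallskip
{\bf Step 1.} We show that $\fs$ is transitive on a dense, open, flow-invariant set.

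Let $\mathcal O$ be the $P$-orbit of the values of $\cK$ over $v_*$. By flow-invariance and density, $\cK$ takes all its values in $\overline{\mathcal O}$. By (C2), the set $\Sigma_0\subset\Sigma$ over which $\cK\in\mathcal O$ is open. It is flow-invariant and contains a dense orbit, so it is connected.

Over $\Sigma_0$, the maps $\cK_r$ and $\cK$ each take values in a single $P$-orbit. Their ranks are therefore constant, and they equal $\rho_*$ because they do so at $v_*$. Each fibre of $\cG\to\cN$ already maps onto $\mathcal O$. Hence $\ker d\cK$ projects onto $T\cN$. By (C1), $\fs$ is locally constant on $\Sigma_0$ and transitive on $\cN$.

The algebras $\bar\fl$ at different points of $\Sigma_0$ are conjugate. By Lemma \ref{recurrence} applied at $v_*$, they are hyperbolic or parabolic lines. So each has one or two zeros on $\RP^1$, and these zeros vary continuously.

We claim that $H_v$ is never a zero of $\bar\fl$ for $v\in\Sigma_0$. Otherwise, since developments are immersions, every orbit passing near $v$ would have such a point near $v$. The dense orbit would then have infinitely many. This is impossible, because $\bar\fl$ is constant along the lifted orbit and the development is injective.

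Thus $\fs_v$ also moves $v$ along its orbit, and so $\fs_v$ is transitive on $\Sigma$ at every $v\in\Sigma_0$. Since $\fs$ preserves $D$ and $\Sigma_0$ is connected, $D$ has no zero on $\Sigma_0$. Hence $\Sigma_0\subset\cW$.

\smallskip
{\bf Step 2.} We show that $\Sigma_0=\Sigma$, and construct an invariant Riemannian metric.

Fix $v\in\Sigma_0$ and $x=\pi(v)$, and put $\fg=\fs_v$. Let $\fk\subset\mathrm{End}(T_xM)$ consist of the linear parts of the elements of $\fg$ that vanish at $x$. By Lemma \ref{compact}(ii), every element of $\fk$ is semisimple with imaginary eigenvalues. So the form $\mathrm{tr}(AB)$ is negative definite on $\fk$.

Thus $\fk$ is the sum of a compact semisimple algebra and a centre that generates a bounded group. The connected group $\mathsf K$ generated by $\fk$ therefore preserves an inner product on $T_xM$.

By Step 1, the $\mathsf K$-orbit of $v$ in the sphere is open. An open orbit of a group of isometries is also closed. So $\mathsf K$ is transitive on the sphere. It is compact, because its closure is irreducible and hence has a centre of dimension at most one.

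By Lemma \ref{compact}(i) and \eqref{constant}, the whole fibre $\pi^{-1}(x)$ lies in $\Sigma_0$, and $\fs$ equals $\fg$ along it. So $\Sigma_0$ is a flow-invariant union of fibres.

Let $x'\in M$ be arbitrary. The geodesics arriving at $x'$ fill a neighbourhood of $x'$. One of them meets the dense open set $\pi(\Sigma_0)$, and hence $x'\in\pi(\Sigma_0)$. Thus $\Sigma_0=\Sigma$.

Near $x$, the algebra $\fg$ is transitive and preserves the oriented geodesics in all directions. Its linear isotropy $\fk$ is irreducible and orthogonal. Hence $\fg$ preserves a Riemannian metric $h$ near $x$, which is unique up to a constant factor. In particular, the isotropy algebra of $\fg$ at $x$ is isomorphic to $\fk$.

\smallskip
{\bf Step 3.} We identify the homogeneous model.

For an $h$-unit vector $v$, let $a(v)\perp v$ be the $h$-acceleration of the unit-speed geodesic of $S$ tangent to $v$. The map $a$ is $\fg$-invariant. It is not zero, since otherwise $D=0$. So the stabilizer $\mathsf K_v$ fixes a nonzero vector orthogonal to $v$.

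We use the list of compact connected groups that are transitive on spheres \cite[7.13]{Bes}. For $\mathrm{SO}(n)$, $\mathrm{Sp}(m)\mathrm{Sp}(1)$, $\mathrm G_2$, $\mathrm{Spin}(7)$ and $\mathrm{Spin}(9)$ there is no such fixed vector. The remaining groups are
\[
\mathrm U(m),\qquad \mathrm{SU}(m),\qquad \mathrm{Sp}(m),\qquad \mathrm{Sp}(m)\mathrm U(1).
\]
For each of them, $a(v)=\beta Jv$ with $\beta>0$ and $J$ an orthogonal complex structure commuting with $\mathsf K$. Thus $J$ is a $\fg$-invariant almost complex structure near $x$.

We claim that $\nabla J=0$. At $x$, this is a $\mathsf K$-invariant tensor of order three. Unless $\mathsf K=\mathrm{SU}(3)$, the group $\mathsf K$ contains either $-1$ or a complex scalar of odd order at least five. Such an element fixes no nonzero tensor of order three.

Suppose that $\mathsf K=\mathrm{SU}(3)$. Then $\fg=\fk\oplus\fm$, with inequivalent irreducible $\fk$-modules of dimensions $8$ and $6$. The only possible proper nonzero ideal is $\fm$.

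If $\fm$ is an ideal, then irreducibility makes it abelian or semisimple. A semisimple algebra of dimension $6$ does not admit $\mathfrak{su}(3)$ as an algebra of derivations. So $\fm$ is abelian, $h$ is flat, and $J$ is translation-invariant. Hence $\nabla J=0$.

If $\fm$ is not an ideal, then $\fg$ is simple of dimension $14$, and so it is a real form of $\mathrm G_2$. It is the compact form, because the maximal compact subalgebra $\mathfrak{so}(4)$ of the split form cannot contain $\mathfrak{su}(3)$. Then $\fl$ acts on $\fg/\fl\cong H\otimes E$ by semisimple maps with imaginary eigenvalues. So $\bar\fl$ is elliptic or zero, contrary to Step 1. This proves the claim.

Hence $(h,J)$ is K\"ahler. Its holomorphic sectional curvature $c$ is constant, because $\fg$ is transitive on the unit tangent bundle. By Lemma \ref{magnetic}, $c=-\beta^2$. Normalize $h$ so that $c=-4$; then $\beta=2$. With this normalization, $h$ and $J$ are determined by the geodesics. The local structures therefore agree on overlaps, and (ii) holds.
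\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
We show that $k(y)\ge c|y|$ for some $c>0$. In case (b) this is clear, since $k=F$.

In case (a), compactness gives $\delta,c_1,c_2>0$ with the following property. Every affinely parametrized geodesic with $|\dot\gamma(0)|=1$ is defined on $[-\delta,\delta]$, and $-c_2\le R\le-c_1$ there.

Consider the solution of $h''+Rh=0$ with $h(0)=1$ and $h'(0)=q$. There is a uniform $c>0$ such that, whenever $|q|\le c$, this solution is positive on $[-\delta,\delta]$ and satisfies $h'(-\delta)<0<h'(\delta)$. It is convex wherever it is positive, so it has no zero on the whole geodesic. Moreover, no nonzero solution has two zeros.

So the development is injective and omits the interval $|q|\le c$. It is contained in $|1/q|<1/c$, where $1/q$ is a projective parameter that vanishes with unit speed at $t=0$. This gives $k(\dot\gamma(0))\ge c$.

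In both cases there are no conjugate points. Alternative (ii) of Theorem \ref{dichotomy} is excluded, since it has $k\equiv0$. So the spray is locally projectively flat, and Lemma \ref{convex} completes the proof.
\end{proof}

\appendix
\section{The invariant measure of a $C^1$ metric}

\begin{proof}[Proof of Lemma \ref{measure}]
Work in a chart, and identify $\Sigma$ locally with $U\times\mathbb S^{n-1}$. Let $B_x$ be the convex body with support function $F(x,\cdot)$. Let $\nu$ be the measure $dx\otimes\sigma_x$, where $\sigma_x$ is the surface area measure of $B_x$.

The measure $F\nu$ is a constant multiple of the Liouville measure on the unit cosphere bundle, transported by $y\mapsto F_y$. So it is globally defined and finite. It has full support, because this map is a homeomorphism by (F1).

Let $\bar S$ be the vector field on $U\times\mathbb S^{n-1}$ induced by $S$. It suffices to prove that
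\begin{equation}\label{divfree}
\int\bar S\phi\;d\nu=0
\end{equation}
for every smooth function $\phi$ with compact support. Indeed, $X=\bar S/|y|$, so \eqref{divfree} says that $\varphi_t$ preserves the globally defined measure $(|y|/F)\,F\nu$. Poincar\'e's theorem then gives the density of recurrent points.

\smallskip
{\bf Step 1.} We approximate $F$. Let $\chi(z,Q)$ be a smooth, compactly supported probability density on $\R^n\times\mathrm{End}(\R^n)$. Put
\[
\Psi(x,y)=(x+\varepsilon z,(1+\varepsilon Q)y),\qquad
F_\varepsilon=\int(F\circ\Psi)\,\chi\,dz\,dQ+\varepsilon\|y\|,
\]
where $\|\cdot\|$ is the Euclidean norm of the chart. Then $F_\varepsilon$ is a smooth, strongly convex Finsler metric, and $F_\varepsilon\to F$ in $C^1_{\rm loc}$. We claim that, locally uniformly,
\begin{equation}\label{EL}
\mathcal E_\varepsilon:=S(\partial_yF_\varepsilon)-\partial_xF_\varepsilon\to0 .
\end{equation}

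This is Friedrichs' commutator lemma. Let $w=F_{y^j}$. By (F2), both $w$ and $Sw=F_{x^j}$ are continuous. Write $\Psi_*S=S+\varepsilon Y$, where $Y$ is smooth, with bounds uniform in $\varepsilon$. In the sense of distributions,
\[
S(w\circ\Psi)=(Sw)\circ\Psi+\varepsilon\,(Yw)\circ\Psi .
\]
Since $y\neq0$, the last term is a combination of first derivatives of $w\circ\Psi$ in $(z,Q)$, with uniformly smooth coefficients. Integrate it against a smooth compactly supported weight, subtract the constant $w(x,y)$ from $w\circ\Psi$, and integrate by parts in $(z,Q)$. The result is bounded by a multiple of the oscillation of $w$ at scale $\varepsilon$, which tends to zero.

Applying this to the weights $\chi$ and $Q^j_i\chi$ gives $S(\partial_yF_\varepsilon)\to F_x$. This proves \eqref{EL}.

\smallskip
{\bf Step 2.} We pass to the limit. Let $\mathsf h_\varepsilon$ be the restriction of the Hessian $(F_\varepsilon)_{yy}$ to $y^\perp$. The geodesics of $F_\varepsilon$ are the orbits of the field $\bar S-\mathsf h_\varepsilon^{-1}\mathcal E_\varepsilon$, where the second term is vertical. By Liouville's theorem, this field preserves $\det\mathsf h_\varepsilon\,dx\,dy$, where $dy$ is the measure on $\mathbb S^{n-1}$. Hence
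\[
\Big|\int\bar S\phi\,\det\mathsf h_\varepsilon\,dx\,dy\Big|
\le C\sup_{\operatorname{supp}\phi}\|\mathcal E_\varepsilon\|
\int_{\pi(\operatorname{supp}\phi)}\int_{\mathbb S^{n-1}} e_{n-2}(\mathsf h_\varepsilon)\,dy\,dx,
\]
where $e_{n-2}$ is the elementary symmetric function of degree $n-2$ of the eigenvalues.

The inner integral on the right is a multiple of an intrinsic volume of the convex body with support function $F_\varepsilon(x,\cdot)$. These bodies converge to $B_x$, so the integral stays bounded. Their surface area measures are $\det\mathsf h_\varepsilon\,dy$, and they converge weakly to $\sigma_x$; see \cite[Chapter 4]{Sc}. Now \eqref{divfree} follows from \eqref{EL}.
\end{proof}

\section{The two-dimensional case}

\begin{proof}[Proof of Lemma \ref{surface}]
We use the notation of \eqref{cartaninv}, and put $\Lambda(x,u,p)=F(x,u;1,p)$. By (F3), along each geodesic there are positive solutions $h_\pm$ of $h''+Rh=0$ with $h_-/h_+=e^{2s}$. The functions $\Phi_\pm=-h_\pm'/h_\pm$ satisfy
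\[
\cT\Phi_\pm=\Phi_\pm^2+R,\qquad \Phi_+-\Phi_-=2\Lambda .
\]
They are $C^1$ functions of $(x,u,p)$. Indeed, the M\"obius map that relates $e^{2s}$ to a smooth projective parameter is determined by three values of the arclength, and these are $C^1$ in the initial data.

Let $\Phi$ be either $\Phi_+$ or $\Phi_-$. We differentiate the integrated form of the Riccati equation with respect to the initial data. This shows that $\Phi_p$ and $\Phi_u$ are differentiable along geodesics, with
\begin{align*}
\cT\Phi_p&=2\Phi\Phi_p+R_p-\Phi_u-f_p\Phi_p,\\
\cT\Phi_u&=2\Phi\Phi_u+R_u-f_u\Phi_p .
\end{align*}
Put $Z_\pm=(\Phi_\pm)_u+(\frac12f_p-\Phi_\pm)(\Phi_\pm)_p$. The first equation gives
\[
\cT(\Phi_\pm)_p-(\Phi_\pm)_u=R_p-2Z_\pm .
\]
Hence the Euler--Lagrange equation $\cT\Lambda_p=\Lambda_u$ says that $Z_+=Z_-$. Denote this common value by $Z$.

Using both equations, the Riccati equation and the definition of $R$, we find
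\[
\cT Z=\big(3\Phi_\pm-\tfrac12f_p\big)Z+R_u+\big(\tfrac12f_p-\Phi_\pm\big)R_p .
\]
Since $\Phi_+\ne\Phi_-$, subtracting these two identities gives $3Z=R_p$. Substituting back gives $\cT R_p=f_pR_p+3R_u$, that is, $I=0$.
\end{proof}

\end{document}
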